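\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ov}{\overline}
\newcommand{\TG}{\widetilde{\Gamma}}

\begin{document}

\title{On the images and kernels of Burau representations\\ at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $t$ be a primitive $d$-th root of unity, $d\geq 3$. We determine the image of Burau's representation of $B_n$ at $t$ for all $n>d$ ($n>2d$ if $d=3,4,6$). This group was previously known up to finite index. We prove that the kernel is normally generated by braids on at most $10d$ strands. For $n>11d$ we give an explicit finite list of relations which presents the image up to a finite central subgroup, and we show that this subgroup can be nontrivial.
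\end{abstract}

\section{Introduction and statements}

This paper studies the quotients of the braid group $B_n=\langle g_1,\ldots,g_{n-1}\rangle$ obtained by evaluating Burau's representation at a root of unity $t$. Squier \cite{Sq} conjectured that the kernel is normally generated by $g_1^k$, where $k$ is the order of $-t$. Funar and Kohno \cite{FK} showed that this fails in general. Their main theorem describes the image of $B_3$: apart from a few small orders it is a finite extension of a triangle group, presented by the braid relation and power relations. Dlugie \cite{Dl} corrected that presentation and found the kernel for nineteen more pairs $(n,k)$, with $4\leq n\leq 10$. These proofs use the hyperbolic orbifolds of Deligne, Mostow and Thurston, which form a finite list once $n\geq4$. We treat every root of unity of order at least $3$ and all sufficiently large $n$.

Throughout, $t$ is a primitive $d$-th root of unity with $d\geq3$, and $k$ is the order of $-t$. Put $R=\Z[t]$, $R_0=\Z[t+\bar t]$ and $s=1-t$. If $d$ is a power of a prime $p$ then $R/sR=\mathbb F_p$, and otherwise $s$ is a unit. The unreduced Burau representation $\beta_t$ acts on the free $R$-module $M_n$ with basis $x_1,\ldots,x_n$ by
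\[ g_ix_i=sx_i+tx_{i+1},\qquad g_ix_{i+1}=x_i,\qquad g_ix_j=x_j\quad (j\neq i,i+1).\]
Let $\Gamma_n$ be its image and $K_n$ its kernel. It preserves the linear form $\partial$ with $\partial x_i=1$. It also preserves the following version of Squier's form, which is linear in the first variable and antilinear in the second:
\[ \lambda(x_i,x_i)=1,\qquad \lambda(x_i,x_j)=s\quad(i<j),\qquad \lambda(x_i,x_j)=0\quad(i>j).\]
The reduced representation is the restriction to $V_n=\ker\partial$. It has the same kernel when $d\nmid n$.

Let $\Lambda_n$ be the group of all $g\in GL_n(R)$ which preserve $\lambda$ and $\partial$, are congruent to a permutation matrix modulo $s$, and have as determinant a power of $-t$. Clearly $\Gamma_n\subset\Lambda_n$.

\begin{theorem}\label{image}
Let $n>d$, and let $n>2d$ if $d\in\{3,4,6\}$. Then $\Gamma_n=\Lambda_n$.
\end{theorem}

The image at $t=-1$ was computed by A'Campo \cite{AC}. For $d\geq3$, Venkataramana \cite{Ve} proved that the image is arithmetic when $n>2d$, and Menet and Nguyen \cite{MN} extended this to $n>d$. We use their results, and what is new is that the index equals one. For images modulo a prime see \cite{Ne}. Theorem \ref{image} answers, at roots of unity, the analogue of Salter's question \cite{Sa} on the generic image. Some hypothesis on $n$ is needed, since the image is not arithmetic for $(n,d)=(4,18)$ (see \cite{McM}).

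\begin{theorem}\label{kernel}
For $n\geq 10d$ the group $K_n$ is the normal closure of $K_{10d}$ in $B_n$. For $n>d$ it is not the normal closure of $K_{d-1}$.
\end{theorem}

We now describe the relations. Write $[a,b]=aba^{-1}b^{-1}$, let $\tau_j=(g_1\cdots g_{j-1})^j$ be the full twist on the first $j$ strands, and set
\[ y_1=\tau_{d+1},\qquad y_{i+1}=g_{d+i}^{-1}\,y_i\,g_{d+i},\qquad \alpha_{i,j}=y_1^{-j-1}\,y_i\,y_1^{j}.\]
Up to the factor $\tau_d$, the braid $y_i$ carries the cable made of the first $d$ strands around strand $d+i$. We attach values $\nu(W)\in R_0$ to the following words, where $0\leq j<d$ and $p$ runs over the prime divisors of $d$:
\begin{equation}\label{table}
\begin{array}{c|c}
W&\nu(W)\\ \hline
\tau_d&1\\
{}[\alpha_{2,j},\alpha_{2,0}]&(t-t^{-1})(t^j-t^{-j})\\
{}[\alpha_{2,j},\alpha_{3,0}]&t^j+t^{-j}-t^{j-1}-t^{1-j}\\
(y_1^{d/p-1}y_2)^p&p(1+t)(1-t^{d/p-1})/(1-t^{d/p})
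\end{array}
\end{equation}

\begin{definition}
For $n\geq d+4$, let $\TG_n$ be the quotient of $B_n$ by the following relations.
\begin{enumerate}
\item {\rm Power relations:} $g_1^k=1$, and $\tau_j^d=1$ for $3\leq j\leq d+1$, $j\neq d$.
\item {\rm Cable relations:} each word $W$ of \eqref{table} commutes with $y_1,g_{d+1},g_{d+2},g_{d+3}$, and $\prod W^{m_W}=1$ whenever the integers $m_W$ satisfy $\sum m_W\nu(W)=0$.
\item {\rm Exchange relation}, only if $d$ is not a prime power: $[g_{d+1}\pi,g_d]=1$. Here $\pi$ is a word in the $\alpha_{2,j}$ and the $W$ such that $\beta_t(\pi)$ sends $x_d-x_{d+1}$ to $x_d-x_{d+2}$.
\end{enumerate}
\end{definition}

It suffices to take $(m_W)$ in a basis of the lattice of solutions. The list is then finite, independent of $n$, and supported on $d+4$ strands. The word $\pi$ is constructed in Section \ref{cables}. Our main result is the following counterpart of the theorem of Funar and Kohno.

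\begin{theorem}\label{pres}
Let $n\geq d+4$. Then $\beta_t$ induces a surjection $\TG_n\to\Gamma_n$, and:
\begin{enumerate}
\item For every $m\leq n-d$, a braid of $B_m$ lies in $K_m$ if and only if it is central in $\TG_n$.
\item If $n>11d$, the kernel of $\TG_n\to\Gamma_n$ is finite and central.
\item If $d$ is a sufficiently large prime, this kernel is nontrivial.
\end{enumerate}
\end{theorem}

The first part characterizes the kernel for any number $m$ of strands. The closest earlier result is the theorem of Brendle, Margalit and Putman \cite{BMP}, which gives normal generators of the kernel at $t=-1$. We do not compute the order of the finite group in the second part, and we do not claim that the constants $10$ and $11$ are optimal. Whether $\Gamma_n$ is arithmetic for $4\leq n\leq d$ remains open in general.

The proofs all use the Heisenberg group attached to a cable of $d$ strands, which already appears in \cite{Ve,MN}. For Theorem \ref{image} we compute the closure of $\Gamma_n$ at all primes and apply the congruence subgroup property. For Theorem \ref{kernel} we let $\Gamma_n$ act on a simply connected complex, following the general plan of \cite{BMP}. The complex is of the kind introduced in \cite{RW} and studied at $t=-1$ in \cite{MPPR}. The proof of centrality is modelled on the classical one for $K_2$ (see \cite{Mi}). Finiteness comes from the signature formula of Gambaudo and Ghys \cite{GG}.

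\section{Braid group representations}

\subsection{The invariant form and its isometries}
This section collects the formulas used later. Let $A_0$ be $R_0$ or its completion at a prime, and let $A=R\otimes_{R_0}A_0=A_0\oplus tA_0$. We write $M,V$ for $M_n,V_n$ with scalars extended to $A$, and we often denote a braid and its matrix by the same letter. Let $G(A)$ be the group of automorphisms of $M$ which preserve $\lambda$ and $\partial$ and are congruent to $1$ modulo $s$.

Note that $s=-t\bar s$. The map $\Tr z=z+t\bar z$ on $A$ has kernel $sA_0$ and image $(1+t)A_0$. On basis vectors one checks that
\[ \lambda(x,x')-t\,\ov{\lambda(x',x)}=s\,\partial x\,\ov{\partial x'}.\]
Thus left and right orthogonality to a vector of $V$ agree, and $\bar s\lambda$ is skew-Hermitian on $V$. The vectors $v_i=x_i-x_{i+1}$ form a basis of $V$. They are orthogonal for non-adjacent indices, and
\[ \lambda(v_i,v_i)=1+t,\quad \lambda(v_i,v_{i+1})=-t,\quad \lambda(v_{i+1},v_i)=-1,\quad g_ix=x-\lambda(x,v_i)v_i.\]
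For $v=\sum a_iv_i$ put $q(v)=\sum a_i\bar a_i-\sum a_{i+1}\bar a_i$. Then
\begin{equation}\label{norm}
\lambda(x+v,x+v)=\lambda(x,x)+\Tr\bigl(\lambda(x,v)+q(v)\bigr)\qquad(x\in M,\ v\in V).
\end{equation}
The vector $w_m=\sum_{i\leq m}t^{i-1}x_i$ satisfies $\lambda(w_m,x_i)=1$ and $\lambda(x_i,w_m)=t^{1-m}$ for $i\leq m$. In particular $\Lambda_m$ fixes $w_m$. The full twist $\tau_m$ acts on $V_m$ by $t^m$. For generic $t$, and hence for all $t$, this gives
\begin{equation}\label{twist}
\tau_mx=t^mx+s\,(\partial x)\,w_m\qquad(x\in M_m).
\end{equation}

We use two classical kinds of isometries. For $v\in V$, the solutions of $\zeta-\bar\zeta=\bar s\lambda(v,v)$ form the coset $\bar sq(v)+A_0$. Each solution which is a unit defines a \emph{reflection} in $G(A)$:
\[ r(v,\zeta)\,x=x-\bar s\,\zeta^{-1}\lambda(x,v)\,v.\]
Next let $e\in V$ be isotropic, $v\in V\cap e^\perp$ and $\Tr z=\lambda(v,v)$. The \emph{Eichler transformation}
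\[ E_e(v,z)\,x=x+\lambda(x,e)v-\bar t\bigl(\lambda(x,v)+z\lambda(x,e)\bigr)e\]
is unipotent and preserves $\lambda$ and $\partial$. For an isometry $g$ preserving $\partial$ we have
\begin{equation}\label{rules}
\begin{gathered}
E_e(v,z)E_e(v',z')=E_e\bigl(v+v',z+z'+\lambda(v',v)\bigr),\qquad gE_e(v,z)g^{-1}=E_{ge}(gv,z),\\
E_{ce}(v,z)=E_e(\bar cv,|c|^2z),\qquad E_e(v+ce,z)=E_e(v,z+\bar c-tc).
\end{gathered}
\end{equation}
We call the class of $v$ modulo $e$ the \emph{vector} of $E_e(v,z)$. Let $U_e(A)$ be the group of the $E_e(sv,z)$ with $v\in V\cap e^\perp$. Here $z$ ranges over $|s|^2q(v)+sA_0$, so $U_e(A)\subset G(A)$. The transvections $T_e(\nu)=E_e(0,-s\nu)$, $\nu\in A_0$, are central in $U_e(A)$.

\begin{lemma}\label{move}
Let $x,x'\in M$ satisfy $\lambda(x,x)=\lambda(x',x')$.
\begin{enumerate}
\item If $x'=x-sv$ with $v\in V$ and $\lambda(x,v)$ a unit, then some $r(v,\zeta)$ sends $x$ to $x'$.
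\item Suppose that $\lambda(x,e)=\lambda(x',e)=a$, where $a$ divides $s$, and that $x'-x\in saV$. Then some element of $U_e(A)$ sends $x$ to $x'$.
\item For $i<j$ the reflection $r_{ij}=r(x_i-x_j,-\bar t)$ has determinant $t^2$. If $x\equiv x_j \bmod s$, then $r_{ij}x\equiv x+s(x_i-x_j)\bmod s^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) take $\zeta=-\bar t\lambda(x,v)$. In (2) take $E_e(v,z)$ with $v=(x'-x)/a$ and $z=-\lambda(x,v)/a$. In both cases the equation required of $\zeta$ or $z$ follows from \eqref{norm}. For (3), note that $r_{ij}x=x-s\lambda(x,x_i-x_j)(x_i-x_j)$.
\end{proof}

\subsection{Cables of $d$ strands}\label{cables}
We now realize Eichler transformations by braids. If $d\mid m$, then $w_m$ is an isotropic vector of $V$, and $\tau_m=T_{w_m}(1)$ by \eqref{twist}. Put $e=w_d$ and $\xi_i=x_{d+i}$, and call the combinations of the $\xi_i$ \emph{outer} vectors. Then $e^\perp$ is the direct sum of $V_d$ and the outer vectors. From \eqref{twist} and $g_{d+i}\xi_{i+1}=\xi_i$ we get
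\begin{equation}\label{push}
y_ix=tx+s(\partial x)(e+\xi_i)\quad(x\in M_d),\qquad y_i\xi=\xi+s\lambda(\xi,\xi_i)e\quad(\xi\mbox{ outer}).
\end{equation}
It follows that $y_1^{-1}y_i=E_e(\bar s(\xi_1-\xi_i),|s|^2)$ for $i\geq2$. Since $y_1e=te$, the rules \eqref{rules} show that
\begin{equation}\label{alpha}
\alpha_{i,j}\mbox{ acts as an element of $U_e(R)$ with vector }\ \bar s\,t^j(\xi_1-\xi_i).
\end{equation}

The next statement is known up to finite index from \cite{Ve,MN}, and the commutator in its proof comes from \cite{Ve}.

\begin{proposition}\label{heis}
Let $m=d\leq n$, or let $m=n$ be a multiple of $d$. Then $U_{w_m}(R)\subset\Gamma_n$.
\end{proposition}
\begin{proof}
Write $w=w_m$. By \eqref{twist}, $\tau_{m-1}v_{m-1}=\bar tv_{m-1}+sw$, which gives
\[ [\tau_{m-1},g_{m-1}]=E_w(-\bar t\bar s\,v_{m-1},\,t|s|^2).\]
Let $L\subset V_m/Rw$ consist of the classes which are vectors of elements of $\Gamma_n\cap U_w(R)$. This is a $B_m$-invariant subgroup. Since $V_m=V_{m-1}\oplus Rw$, the braid $\tau_{m-1}$ acts on it by $\bar t$, so $L$ is an $R$-module. It contains $sv_{m-1}$. As $g_iv_{i+1}=v_{i+1}+v_i$, it contains $sv_i$ for all $i<m$. Together with \eqref{alpha} when $m=d$, this shows that every vector of $U_w(R)$ is realized in $\Gamma_n\cap U_w(R)$.

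It remains to obtain the transvections. For $c\in R_0$, the commutator of elements with vectors $csv_1$ and $sv_2$ is $T_w(|s|^2c)$. Also $T_w(1)=\tau_m$, and $R_0=\Z[|s|^2]=\Z+|s|^2R_0$.
\end{proof}

\begin{proposition}\label{hold}
Each word $W$ of \eqref{table} acts as $T_e(\nu(W))$. The word $\pi$ exists when $s$ is a unit, and all defining relations of $\TG_n$ hold in $\Gamma_n$.
\end{proposition}
\begin{proof}
The commutator of elements with vectors $v,v'$ is $E_e(0,\lambda(v',v)-\lambda(v,v'))$. With \eqref{alpha} and $\lambda(\xi_1-\xi_2,\xi_1-\xi_3)=1$, this gives the second and third lines of \eqref{table}.

For the last line put $l=d/p$, $Y=y_1^{l-1}y_2$ and $a=(1-t^{l-1})/s$. By \eqref{push}, $Y$ multiplies $V_d$ by $t^l$, and $Y^p$ is trivial on $e^\perp$. With $\xi=ta\xi_1+\xi_2$ we find
\[ Yx_1=t^lx_1+s(\xi+ce),\qquad Y\xi=\xi+sc'e,\]
where $c=ta+t^{l-1}$ and $c'=ta^2+sat^l+t^{l-1}$. Hence $Y^px_1=x_1+s\nu e$ with
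\[ \nu=p\,t^{-l}\Bigl(c-\frac{c'}{1+ta}\Bigr)=\frac{p(1+t)a}{1+ta},\]
which is the value in \eqref{table}.

The cable relations follow, because $y_1$ and the $g_{d+i}$ multiply $e$ by roots of unity. The power relations follow from \eqref{twist} and from the fact that $g_1$ is diagonalizable with eigenvalues $1$ and $-t$.

The values in the first and third lines of \eqref{table} generate $R_0$ additively. If $s$ is a unit, write $-s^{-1}=\sum a_jt^j$ with $a_j\in\Z$. Then $\prod\alpha_{2,j}^{a_j}$ has vector $\bar tv_{d+1}$. Multiplying it by suitable words $W$ gives a word $\pi$ acting as $E_e(\bar tv_{d+1},t)$, which sends $v_d$ to $x_d-x_{d+2}$. Finally $g_{d+1}\pi$ fixes $v_d$, so its matrix commutes with that of $g_d$.
\end{proof}

\section{The image of Burau's representation of $B_n$ at roots of unity}

\subsection{The congruence closure}
In this section $n>d$, and $A_0$ runs over the completions of $R_0$ at its primes. Let $\ov\Gamma$ be the closure of $\Gamma_n$ in the compact group $\prod_AGL_n(A)$. We regard each $G(A)$ as a subgroup of this product, and we compare $\ov\Gamma$ with $\prod_AG(A)$.

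The ring $A$ has one or two maximal ideals. In the second case the residue field of $A_0$ contains the distinct residues of $t$ and $t^{-1}$, so it has at least four elements. We deduce:
\begin{equation}\label{unit}
\mbox{if $aA+bA=A$, then $a+cb$ is a unit for some $c\in A_0$.}
\end{equation}
Indeed, each maximal ideal excludes at most one residue class of $c$. If $s$ is not a unit of $A$, then $A$ is local and $A/sA$ is a prime field.

Put $e=w_d$ and $f=g_de=e-v_d$. These vectors are isotropic, with $\lambda(e,f)=-1$ and $\lambda(f,e)=-t$. They span a plane $H$, and $M=H\oplus H^\perp$. By Proposition \ref{heis} and the Chinese remainder theorem, $\ov\Gamma$ contains every $U_e(A)$, and hence every $U_f(A)$.

Let $G_H(A)$ be the subgroup of $G(A)$ acting trivially on $H^\perp$. For each unit $u\equiv1\bmod s$ it contains the element $D(u)$ given by $e\mapsto ue$, $f\mapsto\bar u^{-1}f$. It also contains
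\[ T_e(\nu):f\mapsto f-s\nu e,\qquad T_f(\nu):e\mapsto e+\bar s\nu f\qquad(\nu\in A_0).\]

\begin{lemma}\label{plane}
These elements generate $G_H(A)$. The elements of determinant $1$ in $G_H(A)$ lie in $\ov\Gamma$.
\end{lemma}
\begin{proof}
Let $g\in G_H(A)$ and $ge=ae+bf$. If $a$ is not a unit, then $s$ is a unit, and by \eqref{unit} we can make $a$ a unit by multiplying $g$ by some $T_e(\nu)$. Isotropy of $ge$ means that $\Tr(\ov{b/a})=0$, that is, $b/a\in\bar sA_0$. Similarly, an element of $G_H(A)$ fixing $e$ is some $T_e(\nu)$. Hence $g=T_f(\nu')D(a)T_e(\nu'')$.

If $\det g=1$, then $a=\bar a$, so $a-1\in sA\cap A_0=|s|^2A_0$. Write $a=1-|s|^2c$. The same decomposition, applied to $T_e(1)T_f(c)$, gives $c',c''\in A_0$ with
\begin{equation}\label{four}
D(a)=T_f(c')\,T_e(1)\,T_f(c)\,T_e(c'').
\end{equation}
Thus $g$ is a product of transvections lying in $\ov\Gamma$.
\end{proof}

\begin{lemma}\label{normal}
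Each $D(u)$ normalizes $\ov\Gamma$.
\end{lemma}
\begin{proof}
It suffices to show that $h=[D(u),g_i]$, which lies in the factor $G(A)$, belongs to $\ov\Gamma$. For $i=d$ this follows from Lemma \ref{plane}, as $v_d\in H$. For $i\neq d$ the braid $g_i$ fixes $e$, so $h$ fixes $e$ and acts trivially on $e^\perp/Ae$. By Lemma \ref{move}(2) there is $E\in U_e(A)$ with $Ef=hf$. Then $E^{-1}h$ fixes $e$ and $f$ and is trivial on $H^\perp\cong e^\perp/Ae$. Hence $h=E$.
\end{proof}

Let $\mathcal D$ be the product over all $A$ of the groups $\{D(u)\}$. By Lemma \ref{normal}, $\Delta=\ov\Gamma\,\mathcal D$ is a compact group. By Lemma \ref{plane} it contains every $G_H(A)$.

\begin{lemma}\label{position}
Suppose that $s$ is a unit of $A$ and that $x\in M$ satisfies $\lambda(x,V)=A$. Then $\lambda(Ex,e)$ is a unit for some $E\in U_f(A)$.
\end{lemma}
\begin{proof}
For $v\in V\cap H^\perp$ and $z\in q(v)+sA_0$ we have
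\[ \lambda(E_f(v,z)x,e)=\lambda(x,e)+\lambda(x,v)+z\lambda(x,f).\]
By the hypothesis and the Chinese remainder theorem, we can choose $v$ so that $\lambda(x,e)+\lambda(x,v)$ and $\lambda(x,f)$ generate $A$. Then choose $z$ by \eqref{unit}.
\end{proof}

When $s$ is a unit of $A$, call $v\in V$ \emph{good} if $\lambda(v,V)=A$. Otherwise call $v$ good if it is congruent modulo $s$ to some $x_i-x_j$ with $i\neq j$.

\begin{lemma}\label{good}
If $v$ is good, every reflection $r(v,\zeta)\in G(A)$ lies in $\Delta$.
\end{lemma}
\begin{proof}
It suffices to move $v$ into $H$ by an element of $\ov\Gamma$. If $s$ is a unit, first apply Lemma \ref{position}. Otherwise first apply a braid so that $v\equiv v_d\bmod s$. In both cases $a=\lambda(v,e)$ is now a unit, and the component $v'$ of $v$ in $H^\perp$ is divisible by $s$. An element of $U_e(A)$ with vector $-v'/a$ sends $v$ into $H$.
\end{proof}

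\begin{proposition}\label{local}
The group $\Delta$ contains $\prod_AG(A)$.
\end{proposition}
\begin{proof}
Since $\Delta$ is closed, we may treat one factor. Suppose that $g\in G(A)$ fixes $x_i$ for all $i>j$. Then $g$ preserves $M_j=\{x:\lambda(x_i,x)=0 \mbox{ for } i>j\}$, so $gx_j=x_j-sv$ with $v\in V_j$. If $j=1$ then $g=1$. For $j\geq2$ we shall send $gx_j$ to $x_j$ by elements of $\Delta\cap G(A)$ which fix the $x_i$ with $i>j$. The proposition then follows by induction on $j$. Note that reflections in vectors of $V_j$ fix these $x_i$, and that $\lambda(x_j,v)=\bar a$, where $a$ is the coefficient of $x_j$ in $v$.

\emph{Case 1: $s$ is not a unit.} The vectors $x_i-x_j$, $i<j$, generate $V_j/sV_j$ additively. Applying the reflections $r_{ij}$, we may assume that $v\equiv x_j-x_{j-1}\bmod s$. Then $v$ is good and $a$ is a unit, so Lemmas \ref{move}(1) and \ref{good} apply.

\emph{Case 2: $s$ is a unit and $j=n$.} By Lemma \ref{position} we can move each of $x_n$ and $gx_n$ to a vector whose product with $e$ is a unit. Some $D(u)$ makes the two products equal, and Lemma \ref{move}(2) applies.

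\emph{Case 3: $s$ is a unit and $j<n$.} If $a$ is a unit, then $v$ is good because $\lambda(v_j,v)=\bar a$, and we conclude as in Case 1. Otherwise choose $v'\in V_j$ such that its $x_j$-coefficient and $\lambda(gx_j,v')$ are both units. This is possible because both functionals map $V_j$ onto $A$ and no vector space is a union of two proper subspaces. The vector $v'$ is good. Applying $r(v',\zeta)$ replaces $a$ by $a+\epsilon\zeta^{-1}$, where $\epsilon$ is a unit independent of $\zeta$.

We therefore need $\zeta$, in a given coset of $A_0$, such that $\zeta$ and $a\zeta+\epsilon$ are units. A maximal ideal excludes at most two residue classes, and at most one if it contains $a$. So at most one class is excluded if $A$ is local, and at most three otherwise. A suitable $\zeta$ exists in both cases.
\end{proof}

\subsection{Proof of Theorem \ref{image}}
Suppose first that $d\nmid n$. Over $\Q(t)$ the space $M$ is the orthogonal sum of $V$ and the line through $w_n$. Thus $\Lambda_n$ lies in the unitary group of the non-degenerate isotropic space $V$. Under our hypotheses, the sum of the ranks of $SU(V)$ at the real places of $\Q(t+\bar t)$ is at least $2$. We use two known results.

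\begin{enumerate}
\item[(a)] \emph{The group $\Gamma_n\cap SU(V)$ is an arithmetic subgroup of $SU(V)$.} This is \cite[Theorem 2]{Ve} for $n>2d$. In general it is \cite[Theorem C]{MN}, with all exponents equal to $1$ and $I=\{1,\ldots,d\}$. See \cite{McM} for the identification of their representation with Burau's.
\item[(b)] \emph{Every arithmetic subgroup of $SU(V)$ contains a principal congruence subgroup.} For an isotropic, simply connected, absolutely almost simple group of total archimedean rank at least $2$, the congruence kernel is central \cite{Ra}. It is then dual to the metaplectic kernel, which is trivial if the group of points at some real place is not simply connected \cite{PR}. Here these groups are $SU(a,b)$ with $ab>0$.
\end{enumerate}

By (a) and (b), $\Lambda_n\cap\ov\Gamma=\Gamma_n$; note that a root of unity congruent to $1$ modulo $3$ equals $1$. So we must show that each $g\in\Lambda_n$ lies in $\ov\Gamma$.

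After multiplication by a braid, $g\equiv1\bmod s$. By Proposition \ref{local}, $g=\gamma\delta$ with $\gamma\in\ov\Gamma$ and $\delta\in\mathcal D$. Then $\det\delta=(-t)^i$, with the same integer $i$ in all factors. We claim that $g_d^i\equiv1\bmod s$. This is empty if $s$ is a unit of $R$. Otherwise take a factor $A$ in which $s$ is not a unit. For $u=1+sa$ we have $u-\bar u=s\,\ov{\Tr\bar a}$, so $\det D(u)=u/\bar u\equiv 1\bmod (1-t^2)$. If $i$ were odd, $1-t^2$ would divide $1+t$ in $A$, which is false. So $i$ is even, and the claim follows.

Now $g_d^{-i}\delta$ lies in $\prod G_H(A)$ and has determinant $1$. By Lemma \ref{plane} it belongs to $\ov\Gamma$, and so does $g$.

Suppose next that $d\mid n$. Then $n-1$ satisfies the hypotheses, so $\Lambda_{n-1}=\Gamma_{n-1}$. Let $g\in\Lambda_n$, and assume again that $g\equiv1\bmod s$. Both $x_n$ and $gx_n$ have product $t$ with $w_n$. By Lemma \ref{move}(2) and Proposition \ref{heis} we may assume that $gx_n=x_n$. Then $g$ preserves $M_{n-1}$ and lies in $\Lambda_{n-1}\subset\Gamma_n$. \qed

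\section{The kernel of Burau's representation}

\subsection{A simply connected complex}
From now on the scalars are $R$. In this section we construct an algebraic analogue of the complex of arcs in a punctured disk. A \emph{hyperbolic pair} consists of isotropic vectors $e',f'\in V$ with $\lambda(f',e')=1$.

\begin{lemma}\label{pair}
If $n>(2l+2)d$, then any $l$ vectors of $M$ are orthogonal to some hyperbolic pair.
\end{lemma}
\begin{proof}
For $1\leq j\leq 2l+2$ put $e_j=\sum_{i=1}^dt^{i-1}x_{(j-1)d+i}$ and $f_j=x_{jd}-x_n$. The span $P$ of the $e_j$ is totally isotropic. It is perfectly paired with the span $Q$ of the $f_j$, since $\lambda(f_i,e_j)=t\delta_{ij}$.

The submodules $P'\subset P$ and $Q'\subset Q$ orthogonal to the given vectors are direct summands of corank at most $l$. So the map from $Q'$ to the antidual of $P'$ has rank at least $2$ modulo every maximal ideal. By the elementary divisor theorem for Dedekind rings, its image contains a direct summand of rank $2$. By Steinitz's theorem it therefore contains a unimodular element. This gives $e'\in P'$ and $f'\in Q'$ with $\lambda(f',e')=1$. Replacing $f'$ by $f'-\ov{q(f')}e'$ makes it isotropic.
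\end{proof}

A finite set $T\subset M$ is \emph{free} if the map $V\to R^T$, $v\mapsto(\lambda(v,a))_{a\in T}$, is onto. A \emph{vertex} is a vector $a$ such that $\partial a=\lambda(a,a)=1$, the set $\{a\}$ is free, and $a$ is congruent modulo $s$ to some $x_i$. Let $X_n$ be the $2$-complex whose simplices are the sequences $(a_0,\ldots,a_l)$ of vertices, $l\leq2$, which form a free set and satisfy $\lambda(a_j,a_i)=0$ for $i<j$. The sequences $(x_{n-l},\ldots,x_n)$ are simplices, and $\Gamma_n$ acts on $X_n$.

\begin{lemma}\label{trans}
If $n>6d+2$, then $\Gamma_n$ is transitive on the simplices of each dimension.
\end{lemma}
\begin{proof}
We first move a vertex $a$ to $x_n$, assuming only $n>6d$. By Theorem \ref{image}, $\Gamma_n$ contains the $r_{ij}$, and it contains $U_{e'}(R)$ for every isotropic $e'\in V$. Using a braid and Lemma \ref{move}(3), we may assume that $a\equiv x_n\bmod s^2$.

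Choose a hyperbolic pair $e',f'$ orthogonal to $a$ and $x_n$. There is $v\in V$ with $\lambda(a,v)=1$, and by projection we may take it orthogonal to $e'$ and $f'$. Then $E_{f'}(sv,z)$ sends $a$ to $a-\bar t\bar sf'$. In the same way $x_n$ can be sent to $x_n-\bar t\bar sf'$. Lemma \ref{move}(2), with the isotropic vector $e'$, applies to these two vectors.

If a simplex ends with $x_n$, its other vertices lie in $M_{n-1}$. They form a simplex of $X_{n-1}$, because $V_{n-1}=\{v\in V_n:\lambda(v,x_n)=0\}$. We repeat the argument there.
\end{proof}

\begin{lemma}\label{apex}
Let $n>10d$, let $S$ be a set of at most four vertices, and let $T\subset S$ be free. There is a vertex $x\notin S$ such that $\lambda(x,a)=0$ for all $a\in T$, and such that $T'\cup\{x\}$ is free for every free $T'\subset S$.
\end{lemma}
\begin{proof}
Take a hyperbolic pair $e',f'$ orthogonal to $S$. We first arrange that, for some index $i$,
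\[ \lambda(x_i,e')\equiv1\quad\mbox{and}\quad \lambda(x_i,a)\equiv0\ \ (a\in S)\qquad\mbox{modulo } s.\]
There is nothing to do if $s$ is a unit. Otherwise choose $i$ with $\lambda(x_i,e')\not\equiv0$ and rescale the pair by units. This is possible because the cyclotomic units represent all nonzero classes modulo $s$. The vertices in $S$ are orthogonal to $e'$, so each is congruent to some $x_j$ with $j\neq i$. This gives the second congruence.

As $T$ is free, there is $v\in V$ such that $x'=x_i+sv$ satisfies $\lambda(x',a)=0$ for $a\in T$. Adding a multiple of $f'$ to $v$, we also obtain $\lambda(x',e')=1$. By \eqref{norm}, $\lambda(x',x')=1+\Tr\epsilon$ with $\epsilon\in sR$. Then $x=x'-\bar\epsilon e'$ satisfies $\lambda(x,x)=1$. Finally $\lambda(e',x)$ is a unit while $e'$ is orthogonal to $S$, which gives the assertions on freeness.
\end{proof}

\begin{proposition}\label{sc}
If $n>10d$, every loop in $X_n$ is null-homotopic.
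\end{proposition}
\begin{proof}
Call a vertex $x\notin T$ an \emph{apex} of a free set $T$ of vertices if $T\cup\{x\}$ is free and $\lambda(x,a)=0$ for $a\in T$. By Lemma \ref{apex}, every free set of at most four vertices has an apex. Any edge loop with vertices in such a set is coned off by the apex.

For a free pair $\{a,b\}$ with apex $x$, let $\langle a,b\rangle$ be the homotopy class of the path $a,x,b$. It does not depend on $x$. Indeed, given another apex $x'$, Lemma \ref{apex} provides an apex $x''$ such that $\{a,b,x,x''\}$ and $\{a,b,x',x''\}$ are free. The paths through $x$ and $x'$ are then both homotopic to the path through $x''$.

We have $\langle b,a\rangle=\langle a,b\rangle^{-1}$. If $(a,b)$ is an edge, its class is $\langle a,b\rangle$. If $\{a,b,c\}$ is free, a common apex shows that $\langle a,b\rangle\langle b,c\rangle=\langle a,c\rangle$.

Every loop is thus a product $\langle a_0,a_1\rangle\cdots\langle a_{l-1},a_l\rangle$ with $a_l=a_0$. If $l\geq3$, Lemma \ref{apex} gives $x$ such that $\{a_i,a_{i+1},x\}$ is free for $i=0,1,2$. The product of the first three factors equals $\langle a_0,x\rangle\langle x,a_3\rangle$, so the product can be shortened. For $l\leq2$ it is trivial.
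\end{proof}

\subsection{Proof of the first part of Theorem \ref{kernel}}
It suffices to show that $K_n$ is the normal closure of $K_{n-1}$ when $n>10d$. Let $\mathcal G$ be the quotient of $B_n$ by this normal closure, and let $C$ be the kernel of $\mathcal G\to\Gamma_n$. For $j<n$ the image $\mathcal G_j$ of $B_j$ in $\mathcal G$ maps isomorphically onto $\Gamma_j$.

Consider the graph with vertex set $\mathcal G/\mathcal G_{n-1}$ and edge set $\mathcal G/\mathcal G_{n-2}$, where $g\mathcal G_{n-2}$ goes from $gg_{n-1}\mathcal G_{n-1}$ to $g\mathcal G_{n-1}$. It is well defined because $g_{n-1}$ commutes with $B_{n-2}$. It is connected because $g_{n-1}$ and $B_{n-1}$ generate $B_n$. The normal subgroup $C$ meets $\mathcal G_{n-1}$ trivially, so it acts freely on the graph.

By Theorem \ref{image}, the stabilizers of $x_n$ and of $(x_{n-1},x_n)$ in $\Gamma_n$ are $\Gamma_{n-1}$ and $\Gamma_{n-2}$. By Lemma \ref{trans}, the quotient of our graph by $C$ is therefore the $1$-skeleton of $X_n$.

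The braid relation shows that the edges represented by $1$, $g_{n-2}$ and $g_{n-1}g_{n-2}$ form a closed triangle, with vertices represented by $1$, $g_{n-1}$ and $g_{n-2}g_{n-1}$. It lifts the boundary of $(x_{n-2},x_{n-1},x_n)$. By transitivity, all lifts of boundaries of triangles are closed. So the covering extends to a connected covering of $X_n$ with group $C$, and Proposition \ref{sc} gives $C=1$. \qed

\section{A presentation of the image}

\subsection{Consequences of the cable relations}
Let $n\geq d+4$. The goal of this section is the first part of Theorem \ref{pres}. Put
\[ B'=\langle g_{d+1},\ldots,g_{n-1}\rangle,\qquad \Pi=\langle\tau_d,y_1,\ldots,y_{n-d}\rangle.\]
In $B_n$ the generator $g_{d+i}$ commutes with $\tau_d$, with $y_{i+1}y_i$, and with $y_j$ for $j\neq i,i+1$. This is Artin's action on the loops along which the cable is pushed. Thus $B'$ normalizes $\Pi$, and for $1<i<i'$ the triple $(y_1,y_i,y_{i'})$ is conjugate under $B'$ to $(y_1,y_2,y_3)$. We also have the lantern relation
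\begin{equation}\label{lantern}
g_{d+1}^{2}\,y_2\,y_1=\tau_d\,\tau_{d+2}.
\end{equation}
Let $\widetilde\Pi$ be the image of $\Pi$ in $\TG_n$.

\begin{lemma}\label{inj}
The representation $\beta_t$ is injective on $\widetilde\Pi$.
\end{lemma}
\begin{proof}
The words $W$ lie in $B_{d+3}$. By the cable relations they therefore commute in $\TG_n$ with all of $B'$ and with $y_1$, and hence with $\widetilde\Pi$. Let $\widetilde Z$ be the subgroup they generate. The remaining cable relations say that $\beta_t$ is injective on $\widetilde Z$.

We now compute in $\widetilde\Pi/\widetilde Z$, where $y_1^d=1$. Conjugating the commutators of \eqref{table} by $B'$ and by powers of $y_1$ shows that all the $\alpha_{i,j}$ commute. They generate an abelian normal subgroup $\mathcal A$, and $\widetilde\Pi/\widetilde Z=\mathcal A\langle y_1\rangle$. The rule $X\alpha_{i,j}=\alpha_{i,j+1}$, which is conjugation by $y_1^{-1}$, makes $\mathcal A$ a module over $\Z[X]/(X^d-1)$ with $n-d-1$ generators. For $l=d/p$ we have
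\[ (y_1^{l-1}y_i)^p=y_1^d\,\alpha_{i,(p-1)l}\cdots\alpha_{i,l}\,\alpha_{i,0}.\]
So $\mathcal A$ is killed by $1+X^l+\cdots+X^{(p-1)l}$ for every prime $p\mid d$. The quotient of $\Z[X]/(X^d-1)$ by these elements is the tensor product of the cyclotomic rings of the prime power factors of $d$, which is $R$. Hence $\mathcal A$ is a quotient of $R^{n-d-1}$. By \eqref{alpha}, an element of $\mathcal A$ is then determined by its vector.

Since $y_1e=te$, an element of $\widetilde\Pi$ with trivial matrix has its class in $\mathcal A$. Its vector is zero, so it lies in $\widetilde Z$ and is trivial.
\end{proof}

\begin{proposition}\label{central}
For $m\leq n-d$, a braid $b\in B_m$ is central in $\TG_n$ if and only if $b\in K_m$.
\end{proposition}
\begin{proof}
Let $\mathcal O\subset\TG_n$ be the set of $\widetilde\Pi$-conjugates of $g_d$. We first show that $\beta_t$ is injective on $\mathcal O$. As $y_1$ commutes with $g_d$, it is enough to conjugate by the subgroup of $\widetilde\Pi$ fixing $e$. Its elements act as $E_e(v,z)$ with $v$ outer. If such a matrix commutes with $g_d$, it preserves the line through $v_d$. But
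\[ E_e(v,z)v_d=v_d+tv-(\bar t\lambda(v_d,v)+z)e,\]
and $v_d,e$ are independent modulo outer vectors. Hence $v=0$ and $z=0$, and the element is trivial by Lemma \ref{inj}.

Next let $K'=K_n\cap B'$. We claim that conjugation by $K'$ preserves $\mathcal O$. Since $B'$ normalizes $\Pi$, an element of $B'$ preserves $\mathcal O$ as soon as it conjugates $g_d$ into $\mathcal O$. This holds for $g_{d+i}$ with $i\geq2$. It holds for $g_{d+1}^{-2}=y_2y_1\tau_d^{-1}\tau_{d+2}^{-1}$, by \eqref{lantern}, because $\tau_{d+2}$ commutes with $g_d$. So all pure braids of $B'$ preserve $\mathcal O$. If $d$ is a prime power, reduction modulo $s$ shows that $K'$ consists of pure braids. Otherwise the exchange relation shows that $g_{d+1}$ preserves $\mathcal O$ too. This proves the claim.

The group $K'$ acts trivially on $\beta_t(\mathcal O)$, hence on $\mathcal O$. So it commutes with $g_d$ in $\TG_n$. Being normal in $B'$, it commutes with all $B'$-conjugates of $g_d$. These generate $\langle g_d,\ldots,g_{n-1}\rangle$, because $g_{d+1}g_dg_{d+1}^{-1}=g_d^{-1}g_{d+1}g_d$. It also commutes with $g_1,\ldots,g_{d-1}$. Thus $K'$ is central in $\TG_n$, and so is its conjugate $K_{n-d}\supset K_m$.

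Conversely, if $b$ is central then $bv_i=c_iv_i$ for some scalars $c_i$. Invariance of $\lambda$ gives $c_i\bar c_{i+1}=1$. As $b$ fixes $x_{n-1}$ and $x_n$, all $c_i$ equal $1$ and $\beta_t(b)=1$.
\end{proof}

\subsection{Signatures}
We now detect elements of the kernel by link signatures. Let $\Theta$ be the set of fractions $a/d$ with $0<a<d/2$ and $\gcd(a,d)=1$. It indexes the real places of $\Q(t+\bar t)$. For $\theta\in\Theta$, let $\sigma_\theta(g)$ be the Tristram--Levine signature at $\omega=\exp(2\pi i\theta)$ of the closure of the braid $g$.

Gambaudo and Ghys \cite[Theorem A]{GG} proved that $\sigma_\theta(gg')-\sigma_\theta(g)-\sigma_\theta(g')$ is, up to a fixed sign, the value of Meyer's cocycle on the Burau matrices of $g$ and $g'$ at $\omega$. This is a bounded Borel cocycle on the unitary group. So $S_\theta(g)=\lim\sigma_\theta(g^N)/N$ exists, is invariant under conjugation, and satisfies $S_\theta(g^N)=NS_\theta(g)$.

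On a virtually nilpotent or compact group, averaging shows that such a cocycle is the coboundary of a bounded function. Hence \emph{$S_\theta$ is a homomorphism on every subgroup of $B_n$ whose Burau image at $\omega$ is virtually nilpotent or relatively compact.} By Galois conjugation this applies to $K_n$ and to $\Pi$, for every $\theta$.

Up to a sign convention and an error bounded independently of $N$, the signature of the torus link $T(j,N)$ is a signed count of the pairs $0<l<j$, $0<l'<N$. A pair counts $+1$ if $\theta<l/j+l'/N<\theta+1$, and $-1$ otherwise (compare \cite{GG}). Put $b(x)=\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part. Passing to the limit gives
\begin{equation}\label{sign}
S_\theta(\tau_j)=\sum_{l=1}^{j-1}\bigl(j-2|l-j\theta|\bigr)=2j^2b(\theta)-2b(j\theta).
\end{equation}
Let $\ell:B_n\to\Z$ be the exponent sum, so that $\ell(\tau_j)=j(j-1)$.

\begin{proof}[Proof of the second part of Theorem \ref{kernel}]
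Take $\theta=1/d$. The Hermitian form $\omega^{-1/2}\lambda$ on $V_{d-1}$ has a tridiagonal Gram matrix with least eigenvalue $2\cos\frac\pi d-2\cos\frac{\pi}{d-1}>0$. So $B_{d-1}$ has relatively compact image, and $S_{1/d}$ is a homomorphism on it. Evaluating on $\tau_2$ shows that this homomorphism is $2\ell/d$. Hence $S_{1/d}-2\ell/d$ vanishes on the normal closure of $K_{d-1}$. By \eqref{sign} its value on $\tau_{d+1}^d\in K_n$ is $-4$.
\end{proof}

\begin{lemma}\label{fourier}
For real numbers $c_\theta$ put $F(j)=\sum_{\theta\in\Theta}c_\theta b(j\theta)$. Then $\max_{j\in\Z}|F(j)|\geq\frac1{60}\max|c_\theta|$.
\end{lemma}
\begin{proof}
We have $b(x)=\frac16-\frac1{2\pi^2}\sum_{m\neq0}m^{-2}\exp(2\pi imx)$. Choose $\theta_0$ with $|c_{\theta_0}|$ maximal. Then
\[ \frac1d\sum_{j\bmod d}F(j)\exp(-2\pi ij\theta_0)=-\frac1{2\pi^2}\sum_{m\theta\equiv\theta_0\bmod 1}\frac{c_\theta}{m^2}.\]
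Each value of $|m|$ occurs at most once on the right, and the term with $|m|=1$ is $c_{\theta_0}$. So the absolute value is at least $\frac1{2\pi^2}(2-\frac{\pi^2}6)|c_{\theta_0}|\geq\frac1{60}|c_{\theta_0}|$.
\end{proof}

\begin{lemma}\label{indep}
If $c\,\ell+\sum c_\theta S_\theta$ vanishes on $\tau_j^d$ for all $2\leq j\leq d+1$ with $j\neq d$, then all its coefficients are zero.
\end{lemma}
\begin{proof}
By \eqref{sign}, $cj(j-1)+2j^2F(1)-2F(j)=0$ for these $j$. For $j=d\pm1$ we have $F(j)=F(1)$, so $cj+2(j+1)F(1)=0$ for two values of $j$. Thus $c=F(1)=0$. Then $F$ vanishes identically, and Lemma \ref{fourier} applies.
\end{proof}

\subsection{Proof of Theorem \ref{pres}}
The surjection exists by Proposition \ref{hold}, and the first part is Proposition \ref{central}. Let $C_n$ be the kernel of $\TG_n\to\Gamma_n$.

\medskip\noindent
\emph{Second part.} For $n>11d$, Theorem \ref{kernel} and Proposition \ref{central} show that $C_n$ is central and equals the image of $K_{10d}$. In particular it is a quotient of $C_{11d+1}$, so we may take $n=11d+1$. The arithmetic group $\Gamma_n$ is finitely presented. Hence $C_n$ is a finitely generated abelian group, and it suffices to prove that $\operatorname{Hom}(C_n,\R)=0$.

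A finite index subgroup of $\Gamma_n$ is an irreducible lattice in a product of $|\Theta|$ groups $SU(a,b)$, each of rank at least $11$. In degrees below the real rank, the real cohomology of an irreducible lattice is the continuous cohomology of the ambient group. This is \cite[Theorem C]{BS}, which sharpens Borel's theorem \cite{Bo}. For each factor $H^1_c=0$ and $H^2_c=\R$, so $\dim H^2(\Gamma_n;\R)\leq|\Theta|$. In the exact sequence
\[ \R=H^1(B_n;\R)\longrightarrow\operatorname{Hom}(K_n,\R)^{B_n}\longrightarrow H^2(\Gamma_n;\R)\]
the middle term thus has dimension at most $|\Theta|+1$. By Lemma \ref{indep}, $\ell$ and the $S_\theta$ form a basis of it.

A homomorphism $C_n\to\R$ is an element of this space which vanishes on the power relations. These imply $\tau_2^d=1$, since $k\mid 2d$. By Lemma \ref{indep} the homomorphism is zero.

\medskip\noindent
\emph{Third part.} Let $d$ be a large prime. Put $\mathbf S=(S_\theta)_{\theta\in\Theta}$ and $\mathbf b_j=(b(j\theta))_{\theta\in\Theta}$. Let $\mathcal L\subset\R^\Theta$ be the group generated by the vectors $d\,\mathbf b_j$, $0<j<d/2$. The matrix $(b(ja/d))$ is symmetric. So Lemma \ref{fourier} shows that every nonzero vector of $\mathcal L$ has a coordinate of absolute value at least $d/60$.

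By \eqref{sign}, $\mathbf S$ maps $\tau_d$, the $y_i$ and all $\tau_j^d$ into $\mathcal L$. Hence $\mathbf S(\Pi)\subset\mathcal L$. The cable relators lie in $\Pi$, we have $g_1^k=\tau_2^d$, and there is no exchange relation. So $C_n=1$ would imply $\mathbf S(K_n)\subset\mathcal L$. We construct an element for which this fails.

Let $Z\subset\Pi$ be generated by the words $W$, and put $Z'=g_dZg_d^{-1}$. These groups map onto the groups of all $T_e(\nu)$ and all $T_f(\nu)$, $\nu\in R_0$. They act trivially on $H^\perp$, and through $SL_2(R_0)$ in the basis $e,\bar sf$ of $H\otimes\Q$. For each $\theta$, lift these transvections along their one-parameter subgroups. This gives a homomorphism from the free product $Z*Z'$ to the universal cover of $SL_2(\R)$. Let $\rho_\theta$ be the resulting translation number, normalized to be $1$ on a generator of $\pi_1(SL_2(\R))$.

On $SL_2(\R)$ the bounded class of Meyer's cocycle is $\pm4$ times that of the universal cover (see \cite{BG}). So, for a suitable sign, $S_\theta\mp4\rho_\theta$ is a homomorphism on $Z*Z'$. Since $\rho_\theta$ vanishes on both factors, we get
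\begin{equation}\label{cong}
\mathbf S\equiv(\pm4\rho_\theta)_{\theta\in\Theta}\pmod{\mathcal L}\qquad\mbox{on } Z*Z'.
\end{equation}

The unit $u=(1+t+\bar t)/(1+t^2+\bar t^{\,2})$ of $R_0$ is congruent to $1$ modulo $s$, and it is negative at the places with $\theta$ close to $1/4$. Formula \eqref{four} is valid over $R_0$, and it represents $D(u)$ by a word $P\in Z*Z'$ with four syllables. Let $P^*$ be obtained by inverting each syllable. On matrices this is conjugation by $\operatorname{diag}(1,-1)$. Hence $P^*$ also represents $D(u)$, and $\rho_\theta(P^*)=-\rho_\theta(P)$.

Thus $\kappa=P(P^*)^{-1}$ defines an element of $K_n$, and $\rho_\theta(\kappa)=2\rho_\theta(P)$. This number is bounded by an absolute constant, because the translation number is a quasimorphism and $P$ has four syllables. It is an odd integer at the places where $u<0$. For large $d$ the right side of \eqref{cong} at $\kappa$ is therefore a nonzero vector which is too short to lie in $\mathcal L$. So $\mathbf S(\kappa)\notin\mathcal L$, and $C_n\neq1$. \qed

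\end{document}
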